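\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\newtheorem*{conjecture}{Dimension Drop Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\HD}{\dim_H}
\newcommand{\PD}{\dim_P}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
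\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Dimension drop on homogeneous spaces]{Dimension drop for semigroup actions on homogeneous spaces via perturbation of averaging operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a connected Lie group $G$ and let $F$ be a subsemigroup of $G$. We consider the set of points of $G/\Gamma$ whose $F$-orbit misses a given nonempty open set. We prove that its packing dimension is less than full whenever $F$ is ergodic, and that for every non-ergodic $F$ some such set has measure zero and full Hausdorff dimension. This answers a question of Mirzakhani and settles the Dimension Drop Conjecture of Kleinbock and Mirzadeh. Excursions to the cusp are controlled by expanding an averaging operator about an operator of rank one. For exponentially mixing translations the same expansion shows that avoiding an embedded ball lowers the dimension by at least a constant times its measure, which removes the logarithm from estimates of Kadyrov and of Kleinbock and Mirzadeh.
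\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Orbits that avoid a hole have been studied for almost as long as Hausdorff dimension itself. In 1928 Jarn\'ik \cite{Jarnik} proved that the set $C_N$ of numbers whose continued fraction digits are at most $N$ has dimension strictly less than $1$, and that this dimension tends to $1$ as $N$ grows. Hensley \cite{Hensley} found the size of the deficit,
\begin{equation}\label{hensley}
\HD C_N = 1-\frac{6}{\pi^2N}+O\Big(\frac{\log N}{N^2}\Big),
\end{equation}
and Das, Fishman, Simmons and Urba\'nski \cite{DFSU} expanded it to all orders by treating the hole as a perturbation of an operator with a spectral gap. Since the work of Dani \cite{Dani}, such sets have been viewed as instances of a construction that makes sense on every homogeneous space of finite volume. In that generality even the analogue of Jarn\'ik's strict inequality has remained open. We describe two theorems about it, one qualitative and one quantitative.

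Let $G$ be a connected Lie group of dimension $d\ge1$, let $\Gamma$ be a lattice in $G$, and let $\mu$ be the invariant probability measure on $X=G/\Gamma$. For a nonempty subsemigroup $F\subset G$ and an open set $U\subset X$, put
\[
E(F,U)=\{x\in X: hx\notin U\text{ for all }h\in F\}.
\]
If $F$ acts ergodically and $U\neq\emptyset$, this set is null. Mirzakhani asked whether a null set of this form must have less than full dimension, and Kleinbock and Mirzadeh \cite{KMi2,KMi3} conjectured that it must.

\begin{conjecture}[{\cite[\S1.1]{KMi3}}]
For every $F$ and $U$, either $\mu(E(F,U))>0$ or $\HD E(F,U)<d$.
\end{conjecture}

Two older tools apply to flows (see \cite[\S1]{KMi2}). Quasi-unipotent flows are covered by the theorems of Ratner \cite{Ratner} and Dani--Margulis \cite{DM}, and on a compact space one can use the uniqueness of the measure of maximal entropy. On a noncompact space mass can escape to infinity. This difficulty was overcome for simple groups of real rank one by Einsiedler, Kadyrov and Pohl \cite{EKP}. Guan and Shi \cite{GS} then proved, for every one-parameter flow, the weaker statement that the points whose orbits diverge on average form a set of less than full dimension. Kleinbock and Mirzadeh proved the conjecture for the diagonal flows with equal weights on $\SL_n(\R)/\SL_n(\Z)$ in \cite{KMi2}. In \cite{KMi3} they extended this to $\Ad$-diagonalizable flows on products of irreducible nonuniform quotients of semisimple groups, unbounded in each factor. For exponentially mixing diagonalizable translations of semisimple quotients, Kim and Mor \cite{KimMor} have recently obtained sub-Gaussian large deviation bounds.

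What happens for a general group, or a general semigroup? Already the product of the geodesic flow and the horocycle flow on $(\SL_2(\R)/\SL_2(\Z))^2$ is neither quasi-unipotent nor exponentially mixing, and it has many measures of maximal entropy. A general ergodic semigroup need not even contain an ergodic element. Our main result, Theorem \ref{main}, gives the following complete answer.

\begin{theorem}\label{thmDDC}
Let $G$ be a connected Lie group, $\Gamma$ a lattice in $G$, and $F$ a nonempty subsemigroup of $G$. The following are equivalent:
\begin{itemize}
\item[(a)] $F$ acts ergodically on $(X,\mu)$;
\item[(b)] $\PD E(F,U)<d$ for every nonempty open set $U\subset X$;
\item[(c)] for every open set $U\subset X$, either $\mu(E(F,U))>0$ or $\HD E(F,U)<d$.
\end{itemize}
\end{theorem}

Thus the conjecture holds for every ergodic action, even for the packing dimension $\PD\ge\HD$, and it holds for no other action. In Appendix \ref{appendix} we extend (b) to orbits that only eventually avoid $U$.

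One can next ask for the size of the drop. For exponentially mixing diagonalizable flows on compact spaces, Kadyrov \cite{Kadyrov} proved that a small ball $B$ of radius $r$ satisfies
\[
\HD E(F,B)\le d-c\,\frac{\mu(B)}{\log(1/r)},
\]
and he proposed the sharper bound $d-c\mu(B)$ for embedded balls. A deficit linear in the measure of the hole is what one sees in \eqref{hensley}, and for conformal repellers \cite{FP}. Kleinbock and Mirzadeh obtained estimates, again with a logarithm, for holes with compact complement \cite{KMi1} and for arbitrary holes in the setting of \cite{KMi2}. They also indicate how the argument of \cite{KMi3} can be made effective.

Give $X$ the metric induced by a right-invariant Riemannian metric on $G$. Write $E(g,U)$ for $E(\{g^k:k\ge1\},U)$, and let $\sigma_sU=\{x:\dist(x,X\setminus U)>s\}$. Call the ball $B(x_0,r)$ \emph{embedded} if $b\mapsto bx_0$ is injective on the ball of radius $r$ about the identity.

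\begin{theorem}\label{thmeff}
Suppose that $g\in G$ is exponentially mixing on $X$ (Definition \ref{defmix}). There are $c,s_0>0$ such that:
\begin{itemize}
\item[(i)] for every open set $U$ and every $0<s\le s_0$,
\[
\PD E(g,U)\le d-c\,\frac{\mu(\sigma_sU)-s}{\log(1/s)};
\]
\item[(ii)] for every embedded ball $B$, we have $\PD E(g,B)\le d-c\,\mu(B)$.
\end{itemize}
\end{theorem}

Here $X$ need not be compact, $g$ need not be diagonalizable, and $c$ does not depend on the center of the ball. The bounds pass to any flow that contains $g$.

\bigskip

{\bf Outline.} Section \ref{secabstract} adapts the perturbation formula of \cite{DFSU} to sublinear perturbations. Section \ref{secsetting} collects the facts we need about homogeneous spaces. In Section \ref{secstatement} we state the main result and deduce Theorem \ref{thmDDC}. Sections \ref{secgap} and \ref{secqu} treat the two extreme kinds of translation, the exponentially mixing and the quasi-unipotent. Section \ref{seclocal} combines them to obtain a local dimension drop for a single translation, ergodic or not. Section \ref{secproof} makes the drop global by an induction on normal subgroups. Theorem \ref{thmeff} is proved in Section \ref{secsmall}, and Section \ref{secopen} lists some remaining questions.

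\bigskip

{\bf Conventions.} We write $A\lesssim B$ for $A=O(B)$, and $\mu(f)$ for $\int f\,d\mu$. The norm of a function is its $L^2$ norm unless it carries a subscript. An action is ergodic if every invariant function in $L^2$ is constant. The empty set has dimension $-\infty$. Packing dimension is stable under countable unions, invariant under bi-Lipschitz maps, and at most the upper box dimension. Lie algebras are denoted by gothic letters, and $A^0$ is the identity component of a group $A$.

\section{An abstract operator inequality}\label{secabstract}

The idea of \cite[\S2]{DFSU} is to write an operator as one of rank one plus a remainder. Summing a geometric series in the remainder turns the existence of an eigenfunction into a single scalar equation. Our remainder will involve a supremum over balls, so it will only be sublinear. The series can still be summed, and the scalar equation becomes an inequality.

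\begin{notation}
Let $(X,\mu)$ be a probability space, and let $\mathcal C$ be the cone of measurable functions $f:X\to[0,\infty]$ with $\|f\|<\infty$. Inequalities between functions are meant at every point. A map $\Delta:\mathcal C\to\mathcal C$ is \emph{sublinear} if $\Delta(\sum_pc_pf_p)\le\sum_pc_p\Delta f_p$ whenever $c_p>0$, $f_p\in\mathcal C$ and the countable sum $\sum_pc_pf_p$ lies in $\mathcal C$.
\end{notation}

\begin{proposition}\label{propabstract}
Let $\psi:X\to[0,1]$ be measurable, and let $\Delta$ be sublinear with $\|\Delta f\|\le\epsilon\|f\|$ for all $f\in\mathcal C$. Suppose that $\lambda>\epsilon$ and
\begin{equation}\label{scalar}
\sum_{p=0}^\infty\lambda^{-p}\mu(\psi\,\Delta^p\one)\le\lambda .
\end{equation}
Then $V=\sum_{p\ge0}\lambda^{-p}\Delta^p\one$ lies in $\mathcal C$, and
\begin{equation}\label{super}
V\ge1,\qquad \mu(\psi V)\le\lambda,\qquad \mu(\psi V)+\Delta V\le\lambda V .
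\end{equation}
If $0<r\le1$ and $\epsilon\le r^2/2$, then the hypotheses hold for $\lambda=\mu(\psi)+r$.
\end{proposition}

\begin{proof}
The $p$th term of $V$ has norm at most $(\epsilon/\lambda)^p$, so $V\in\mathcal C$. The left side of \eqref{scalar} is $\mu(\psi V)$, and sublinearity gives $\lambda+\Delta V\le\lambda V$. This proves \eqref{super}. In the last assertion $\epsilon/\lambda\le r/2$, so the left side of \eqref{scalar} is at most $\mu(\psi)+\sum_{p\ge1}(r/2)^p\le\mu(\psi)+r$.
\end{proof}

\begin{remark}
If $\Delta$ is linear, equality in \eqref{scalar} says that $V$ is an eigenfunction of $f\mapsto\mu(\psi f)+\Delta f$. This is the counterpart of the equation in \cite[Theorem 2.1]{DFSU}. For us $V$ will play the role of a height function in the sense of \cite{EMM}, and its construction uses no description of the cusp.
\end{remark}

\section{Homogeneous spaces and their factors}\label{secsetting}

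\subsection{Escape rates and dimension}
Fix a Euclidean norm on $\g$ and the associated right-invariant metric. Put $|b|=\dist(b,e)$ and $B_r=\{b:|b|<r\}$. Then $|b^{-1}|=|b|$, $|bb'|\le|b|+|b'|$, $|\exp v|\le\|v\|$ and $B(x,r)=B_rx$. Translation by $a\in G$ is $\|\Ad a\|$-Lipschitz on $X$.

\begin{lemma}\label{lemcover}
Let $U,W\subset X$ be open, let $r,\gamma>0$, and let $\Lambda>1$ satisfy $\Lambda\ge\|\Ad a\|$. If
\[
\mu\{x\in W: a^kx\notin\sigma_rU\text{ for }1\le k\le n\}\lesssim e^{-\gamma n}\qquad(n\ge1),
\]
then $\PD(E(a,U)\cap W)\le d-\gamma/\log\Lambda$.
\end{lemma}

\begin{proof}
If $x$ is within $r\Lambda^{-n}$ of $E(a,U)$, then $a^kx\notin\sigma_rU$ for $1\le k\le n$. So for compact $K\subset W$ and small $t$, the $t$-neighborhood of $E(a,U)\cap K$ has measure $\lesssim t^{\gamma/\log\Lambda}$. This bounds the upper box dimension of $E(a,U)\cap K$, and countably many such $K$ cover $W$.
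\end{proof}

\subsection{Horospherical subgroups}
Given $g\in G$, write $\g=\g^+\oplus\g^0\oplus\g^-$, where the summands collect the generalized eigenspaces of $\Ad g$ for the eigenvalues of modulus $>1$, $=1$ and $<1$. The subgroup $H=\exp\g^+$ is connected, nilpotent and $\Ad$-unipotent, and it is normalized by $g$. The subalgebra $\n_g$ generated by $\g^+$ and $\g^-$ is normalized by $\g^0$, so it is an ideal. Let $N_g$ be the corresponding connected normal subgroup.

A linear map is \emph{quasi-unipotent} if all its eigenvalues have modulus one. We call $g$ quasi-unipotent if $\Ad g$ is. Since $G$ has a lattice, $|\det\Ad g|=1$, so this happens exactly when $\g^+=0$.

The next lemma compares true orbits with orbits that are perturbed at random along $H$. Such perturbations are a familiar device; see for instance \cite[\S3]{KimMor}.

\begin{lemma}\label{lemshadow}
Let $a=g^m$. Let $v_1,\dots,v_n$ be random vectors in $\g^+$, and let $x_0$ be independent of them with law $\mu$. Put $x_k=\exp(v_k)ax_{k-1}$ and $z=a^{-n}x_n$. Then $z$ has law $\mu$, it is independent of $(v_1,\dots,v_n)$, and
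\[
\dist(a^kz,x_k)\le\sum_{j=1}^{n-k}\|\Ad(a^{-j})v_{k+j}\|\qquad(0\le k\le n).
\]
\end{lemma}

\begin{proof}
Given the $v_k$, the point $z$ is a fixed translate of $x_0$, so its conditional law is $\mu$. The estimate follows from $a^{-j}x_{k+j}=\exp(\Ad(a^{-j})v_{k+j})\,a^{-(j-1)}x_{k+j-1}$.
\end{proof}

\begin{definition}\label{defmix}
Fix a basis of $\g$, acting on functions on $X$ by differentiation. Let $\|f\|_\ell$ be the sum of $\|\mathcal Df\|$ over the monomials $\mathcal D$ of degree at most $\ell$ in this basis. We call $g$ \emph{exponentially mixing} if there are $\beta>0$ and $\ell$ such that
\[
\big|\mu\big((f_1\circ g^m)f_2\big)-\mu(f_1)\mu(f_2)\big|\lesssim e^{-\beta m}\|f_1\|_\ell\|f_2\|_\ell
\]
for all $m\ge0$ and all smooth $f_1,f_2$ whose derivatives of every order lie in $L^2$.
\end{definition}

\subsection{Factors}\label{subfactors}
Suppose that $G$ is simply connected. A connected normal Lie subgroup $N$ is then closed, and $G/N$ is simply connected. Put $D=\overline{N\Gamma}$ and
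\[
Y_N=G/D=(G/N)/(D/N),
\]
and let $\pi_N:X\to Y_N$ be the projection. It is open, and it carries $\mu$ to an invariant probability measure. Note that $D/N$ need not be discrete.

The fiber of $\pi_N$ through $x$ is $\overline{Nx}$. Hence the closed $N$-invariant subsets of $X$ are the preimages of the closed subsets of $Y_N$. Likewise an $N$-invariant function in $L^2(X)$ comes from $L^2(Y_N)$. Indeed, its lift to $G$ is right-invariant under $N$ and $\Gamma$, and hence under $D$, because translation is continuous on $L^1_{\rm loc}(G)$.

We call $g$ \emph{quasi-unipotent modulo $N$} if its action on $\g/\n$ is quasi-unipotent, or equivalently if $N_g\subset N$.

\subsection{Results from the literature}
In the following statements $G$ is any connected Lie group and $\Gamma$ is any lattice in it.

\begin{itemize}
\item[(A1)] Ratner's theorems \cite[Theorems A and B, Corollary A]{Ratner}: there is a countable family $\mathcal P$ of closed connected subgroups $P$, for each of which $P\Gamma/\Gamma$ is closed and carries a $P$-invariant probability measure, with the following property. Every connected $\Ad$-unipotent subgroup $H$ lies in some $P\in\mathcal P$ with $\overline{H\Gamma}=P\Gamma$. If $H$ is a one-parameter subgroup, then the forward orbit of the identity coset equidistributes for that measure.

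\item[(A2)] The Mautner phenomenon: in a unitary representation of $G$, a vector fixed by $g$ is fixed by $N_g$. If $\ad v$ is nilpotent, then a vector fixed by $\exp(\R v)$ is fixed by the connected subgroup whose Lie algebra is the ideal generated by $[v,\g]$. The first statement is Mautner's lemma, and the second is a case of \cite[Theorem 1.1]{Moore}. Neither requires a lattice.

\item[(A3)] Structure at infinity: there are finitely many (possibly no) surjective homomorphisms $q_i:G\to G_i$ with the following properties. Each $G_i$ is semisimple with trivial center and no compact factors, $q_i(\Gamma)$ is an irreducible nonuniform lattice in $G_i$, and the induced maps $p_i:X\to X_i=G_i/q_i(\Gamma)$ combine to a proper map $X\to\prod_iX_i$. This follows from \cite[Lemma 6.1]{BQ} and \cite[Theorem 5.22]{Rag}, after discarding the compact irreducible factors. A reduction of this kind is also used in \cite{GS}.

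\item[(A4)] Exponential mixing: every element of $G_i$ that is not quasi-unipotent is exponentially mixing on $X_i$ \cite[Theorem 1.12 and Corollary 3.5]{KM99}.

\item[(A5)] Zassenhaus neighborhoods: there is $\epsilon_0>0$ such that for every discrete subgroup $\Gamma'\subset G$, the set $\log(\Gamma'\cap B_{\epsilon_0})$ lies in a nilpotent subalgebra of $\g$ \cite[Theorem 8.16 and its proof]{Rag}. This is used only for Theorem \ref{thmeff}(ii).
\end{itemize}

\section{Statement of the main result}\label{secstatement}

\begin{theorem}\label{main}
Let $G$ be a connected Lie group, $\Gamma$ a lattice in $G$, and $F$ a nonempty subsemigroup of $G$.
\begin{itemize}
\item[(i)] If $F$ is ergodic, then every closed set $E\ne X$ with $FE\subset E$ has $\PD E<d$.
\item[(ii)] If $F$ is not ergodic, then there is a nonconstant smooth $F$-invariant function $X\to\R$.
\end{itemize}
\end{theorem}

\begin{remark}
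The substance of the theorem is (i). For flows, (ii) belongs to the classical theory of ergodic decompositions \cite{BM,Starkov}. We prove it for semigroups because it follows quickly from the tools needed for (i).
\end{remark}

\begin{proof}[Proof of Theorem \ref{thmDDC} assuming Theorem \ref{main}]
If $U\ne\emptyset$, then $E(F,U)$ is a proper closed subset of $X$ that $F$ maps into itself. So (a) implies (b), which clearly implies (c).

Suppose that $F$ is not ergodic, and let $\varphi$ be the function given by (ii). Since $X$ is connected, $\varphi$ is the first coordinate of some chart with image $I_0\times(0,1)^{d-1}$, where $I_0$ is an open interval. Choose a compact Lebesgue null set $Z\subset I_0$ of Hausdorff dimension $1$. By Fubini's theorem $\int\mu(\varphi^{-1}(Z+t))\,dt=0$. So there is $t$ such that $Z+t\subset I_0$ and $E=\varphi^{-1}(Z+t)$ is null. This set is closed and invariant, so $E=E(F,X\setminus E)$. In the chart it is the product of $Z+t$ with a cube, so $\HD E=d$. Thus (c) fails.
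\end{proof}

\section{Spectral gap in the exponentially mixing case}\label{secgap}

In this section $g$ is exponentially mixing. For a function $f$ on $X$ put
\[
f^{[r]}(x)=\sup_{b\in B_r}|f(bx)|.
\]
This function is lower semicontinuous, and hence Borel.

\begin{proposition}\label{propproduct}
There are $\kappa>0$ and $m_0$ such that for all $m\ge m_0$, all $n\ge1$ and all Borel $\psi:X\to[0,1]$,
\[
\int_X\prod_{k=1}^n\psi(g^{mk}x)\,d\mu(x)\le\big(\mu(\psi^{[r]})+r\big)^n,\qquad\text{where }r=e^{-\kappa m}.
\]
\end{proposition}

Bounds of this shape are classical for random walks on expander graphs \cite{AKS}. Khayutin \cite{Khayutin} used a spectral gap to prove large deviation bounds on $S$-arithmetic quotients, and \cite{KimMor} proves such bounds in the real diagonalizable case by martingale methods. Our proof combines Proposition \ref{propabstract} with Margulis's thickening of unstable leaves, as used in \cite{KM96}.

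\begin{proof}
Let $\beta,\ell$ be as in Definition \ref{defmix}, and put
\[
\kappa=\frac{\beta}{6d+4\ell+3},\qquad a=g^m,\qquad \rho=r^2 .
\]
Throughout, $m$ is large, and implied constants do not depend on $m$, $n$ or $\psi$.

\emph{The operators.} Fix smooth compactly supported probability densities on the open unit balls of $\g^+$ and $\g^0\oplus\g^-$. Let $v\in\g^+$ and $w\in\g^0\oplus\g^-$ be independent random vectors such that $v/\rho$ and $w/\rho$ have these densities. The element $b=\exp(w)\exp(v)$ has a smooth density on $G$, supported in $B_{2\rho}$, whose $C^j$ norm is $O_j(\rho^{-d-j})$. Let $b'$ be an independent copy of $b$, and define
\[
Tf(x)=\EE f(a\exp(v)x),\qquad Lf(x)=\EE f(b'abx),\qquad Rf=Lf-\mu(f).
\]
Note that $\mu(Lf)=\mu(f)$. Since $\|\Ad(a)w\|\lesssim m^d\rho$, we have
\begin{equation}\label{thicken}
b'ab=b''a\exp(v),\qquad\text{where }b''=b'\exp(\Ad(a)w)\in B_{r/2}.
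\end{equation}

\emph{The remainder is small.} We claim that
\begin{equation}\label{gap}
\|(Rf)^{[1]}\|\le\tfrac12r^2\|f\|\qquad(f\in L^2).
\end{equation}
Put $\Theta f(x)=\EE f(bx)$. Then $Rf=\Theta(\tilde f\circ a)$, where $\tilde f=\Theta(f-\mu(f))$ has mean zero and $\|\tilde f\|_\ell\lesssim\rho^{-d-\ell}\|f\|$. Let $\mathcal D$ be a monomial of degree at most $d$. Then $\mathcal D\Theta$ is convolution with a derivative of the density of $b$, so its adjoint satisfies $\|(\mathcal D\Theta)^*f'\|_\ell\lesssim\rho^{-2d-\ell}\|f'\|$ for all $f'\in L^2$. By exponential mixing and duality,
\[
\|\mathcal DRf\|\lesssim e^{-\beta m}\rho^{-3d-2\ell}\|f\|=r^3\|f\|.
\]
Now apply Sobolev's inequality on $B_2\subset G$ to the smooth function $h\mapsto Rf(hx)$:
\[
(Rf)^{[1]}(x)^2\lesssim\sum_{\mathcal D}\int_{B_2}|\mathcal DRf(hx)|^2\,dh .
\]
As this inequality is applied on $G$, its constant does not involve the injectivity radius at $x$. Integrating over $x$ gives $\|(Rf)^{[1]}\|\lesssim r^3\|f\|$, and hence \eqref{gap}.

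\emph{Iteration.} Put $\Delta f=(R(\psi^{[r]}f))^{[1]}$. By monotone convergence, $L$ and $\mu$ commute with countable sums in $\mathcal C$, so $\Delta$ is sublinear. By \eqref{gap}, Proposition \ref{propabstract} applies to $\psi^{[r]}$ and $\Delta$, with $\lambda=\mu(\psi^{[r]})+r$. Let $V$ be the resulting function. Define $f_0=\one$ and $f_{k+1}=T(\psi^{[r/2]}f_k)$. We claim that for all $k\ge0$,
\begin{equation}\label{induct}
f_k^{[1]}\le\lambda^kV\qquad\text{and}\qquad f_{k+1}\le\lambda^kL(\psi^{[r]}V).
\end{equation}
The first inequality holds for $k=0$. If it holds for $k$, then
\[
(\psi^{[r/2]}f_k)(y)\le\lambda^k(\psi^{[r]}V)(b''y)\qquad(y\in X,\ b''\in B_{r/2}),
\]
and \eqref{thicken} gives the second. In turn the second inequality and \eqref{super} give
\[
f_{k+1}^{[1]}\le\lambda^k\big(\mu(\psi^{[r]}V)+\Delta V\big)\le\lambda^{k+1}V .
\]
This proves \eqref{induct}. In particular $\mu(f_n)\le\lambda^{n-1}\mu(\psi^{[r]}V)\le\lambda^n$.

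Finally, apply Lemma \ref{lemshadow} with the $v_k$ independent copies of $\Ad(a)v$. Then $(x_k)$ is a Markov chain with transition operator $T$. Since $\|\Ad(a^{-1})|_{\g^+}\|\le1/2$, we have $\dist(a^kz,x_k)\le2\rho<r/2$. Therefore
\[
\EE\prod_{k=1}^n\psi(a^kz)\le\EE\prod_{k=1}^n\psi^{[r/2]}(x_k)=\mu(f_n)\le\lambda^n.\qedhere
\]
\end{proof}

\begin{corollary}\label{corcusp}
For every $0<\delta\le1$ there is a compact set $K\subset X$ such that:
\begin{itemize}
\item[(i)] for all sufficiently large $m$ and all $n\ge1$,
\[
\mu\big\{x:\#\{1\le k\le n:g^{mk}x\notin K\}\ge\delta n\big\}\le2^{-n};
\]
\item[(ii)] every $H$-invariant probability measure $\omega$ on $X$ satisfies
\[
\limsup_{m\to\infty}\omega\{x:g^mx\notin K\}\le\delta .
\]
\end{itemize}
\end{corollary}

\begin{proof}
Put $\eta=\min(\delta,6^{-1/\delta})$. Let $K$ be the closed $1$-neighborhood of a compact set of measure at least $1-\eta$, and let $\chi=\one_{X\setminus K}$. Then $\mu(\chi^{[1]})\le\eta$.

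For (i), apply Proposition \ref{propproduct} to $\psi=\max(\eta,\chi)$, with $m$ so large that $r\le\eta$. The integral is at most $(3\eta)^n$, and on the set in question the integrand is at least $\eta^{(1-\delta)n}$. So that set has measure at most $(3\eta^\delta)^n\le2^{-n}$.

For (ii), write $T_m,L_m,R_m$ for the operators above. By invariance, $\omega(\chi\circ g^m)=\omega(T_m\chi)$. By \eqref{thicken} and \eqref{gap}, for every $x$ we have
\[
T_m\chi(x)\le L_m\chi^{[1]}(x)\le\eta+|R_m\chi^{[1]}(x)|\le\eta+\frac{e^{-2\kappa m}}{\mu(B(x,1))^{1/2}} .
\]
Since also $T_m\chi\le1$, the claim follows by bounded convergence.
\end{proof}

\section{Recurrence in the quasi-unipotent case}\label{secqu}

In Sections \ref{secqu}--\ref{secproof} we assume that $G$ is simply connected. This costs nothing, since we may replace $\Gamma$ and $F$ by their preimages in the universal cover. Then $\Aut G=\Aut\g$ is a real algebraic group.

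Let $D$ be a closed subgroup of $G$ such that $Y=G/D$ has an invariant probability measure. A bijection $\phi:Y\to Y$ is \emph{affine} with \emph{linear part} $\alpha\in\Aut G$ if $\phi(hy)=\alpha(h)\phi(y)$ for all $h$ and $y$. Such a map preserves the measure, because the invariant probability measure is unique.

The next proposition does not assume that $G$ has a lattice. Its proof uses two standard reductions: adjoining a torus to remove the elliptic part of $\alpha$, and passing to the normalizer of $D^0$ (cf.\ \cite{Starkov,Witte}).

\begin{proposition}\label{propqu}
Let $\phi$ be an affine map of $Y$ with quasi-unipotent linear part $\alpha$, and let $\alpha_u$ be the unipotent part of $\alpha$. Let $\mathfrak m$ be the ideal of $\g$ generated by $(\log\alpha_u)\g$, and let $M$ be the corresponding connected subgroup.
\begin{itemize}
\item[(i)] For every open $O\subset Y$ and every $y\in O$, the set $\{k\ge1:\phi^ky\in O\}$ has positive lower density.
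\item[(ii)] For all $x\in G$ outside a countable union of hypersurfaces, the point $y=xD$ satisfies $My\subset\overline{\{\phi^ky:k\in\Z\}}$.
\item[(iii)] Every $\phi$-invariant function in $L^2(Y)$ is $M$-invariant.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\alpha=\alpha_e\alpha_u$ be the Jordan decomposition. The closure $\T$ of the group generated by $\alpha_e$ is compact and abelian. Replacing $\phi$ by a power does not change $M$, so we may assume that $\T$ is connected.

\emph{Suspension.} Let $S=G\rtimes(\T\times\R)$, where $s\in\R$ acts by $\alpha_u^s$. Write $u_s=\exp(sv)$ for the element $(e,s)$ of $\T\times\R$. Then $\ad v$ is nilpotent and $[v,\g]=(\log\alpha_u)\g$. The element $\tau=(\alpha_e,1)$ acts on $G$ by $\alpha$.

Choose $b\in G$ with $\phi(D)=bD$. Comparing stabilizers gives $\alpha(D)=bDb^{-1}$, so $\zeta=b^{-1}\tau$ normalizes $D$. Thus $D_S=D\langle\zeta\rangle$ is a closed subgroup of $S$ with $D_S\cap G=D$. We regard $Y$ as a subset of $Z=S/D_S$. On it $\tau$ acts as $\phi$, because $\tau xD_S=\alpha(x)b\zeta D_S=\alpha(x)bD_S$.

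The map $(t,y)\mapsto ty$ identifies $Z$ with the quotient of $(\T\times\R)\times Y$ by the relation $(t\tau,y)\sim(t,\phi y)$. The product measure therefore induces a finite $S$-invariant measure on $Z$. For open $O\subset Y$, the set $\tilde O=(\T\times(-\frac12,\frac12))O$ is open in $Z$, and for $y\in Y$ we have
\begin{equation}\label{section}
u_sy\in\tilde O\iff\phi^ky\in O\text{ for some $k\in\Z$ with }|s-k|<\tfrac12 .
\end{equation}

\emph{Reduction to a lattice.} Let $S_1\supset D_S$ be the normalizer of $D^0$ in $S$. The map $xD_S\mapsto\Ad(x)\mathfrak d$ from $Z$ to a Grassmannian is equivariant, and a recurrent point of a unipotent flow on a Grassmannian is fixed. By Poincar\'e recurrence, $u_s$ fixes $\Ad(x)\mathfrak d$ for almost every $x$, and by continuity for every $x$. Thus $x^{-1}u_sx\in S_1^0$ for all $x\in S$ and $s\in\R$.

By \cite[Lemma 1.6]{Rag}, $S_1/D_S$ has a finite invariant measure. Its component through the identity coset is closed in $Z$, and is the quotient of the connected group $S_1^0/D^0$ by a lattice. We apply (A1) there to the flows $x^{-1}u_sx$, and obtain a countable family of connected subgroups $P\subset S$ with the following property. For every $x\in S$, the family contains some $P$ such that $\Ad(x^{-1})v\in\p$ and the forward orbit of $xD_S$ equidistributes for a probability measure with support $xPD_S/D_S$.

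\emph{Proof of (i).} The point $y$ lies in the support of this measure. So its orbit spends a positive lower proportion of time in $\tilde O$, and \eqref{section} gives (i).

\emph{Proof of (ii).} For each $P$, the set $\{x\in G:\Ad(x^{-1})v\in\p\}$ is defined by analytic equations. So it is either all of $G$ or contained in countably many hypersurfaces. Suppose that $x$ lies in none of the sets of the second kind. For the group $P$ attached to $x$, the algebra $\p$ then contains the span of $\Ad(G)v$. This span is $\Ad(G)$-invariant and contains $[v,\g]$, so it contains $\mathfrak m$. Hence $My=xMD_S/D_S$ lies in the closure of $\{u_sy\}$, and \eqref{section} gives (ii).

\emph{Proof of (iii).} If $f\in L^2(Y)$ is $\phi$-invariant, then $ty\mapsto f(y)$ defines a $u_s$-invariant function in $L^2(Z)$. By (A2) this function is $M$-invariant. Since $\T\times\R$ normalizes $M$, Fubini's theorem shows that $f$ is $M$-invariant.
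\end{proof}

An unbounded group of matrices may have only bounded cyclic subgroups. We will use the following known consequence of Schur's theorem to find an unbounded cyclic subgroup in its closure.

\begin{lemma}\label{lemschur}
Let $A$ be a Lie group in which every element generates a relatively compact subgroup. Then every continuous finite-dimensional real representation of $A$ has bounded image.
\end{lemma}

\begin{proof}
The image of $\mathfrak a$ consists of semisimple matrices with imaginary spectrum, so $-\operatorname{tr}(vw)$ is an invariant inner product on it. It is therefore the sum of its center and a compact semisimple algebra, and the image of $A^0$ is bounded. Hence the space of $A^0$-invariant quadratic forms contains a positive definite form $q$.

The group $A$ acts on this space through the torsion group $A/A^0$. By Schur's theorem \cite[\S36]{CR}, a linear torsion group over $\mathbb C$ has an abelian subgroup of finite index. That subgroup is diagonalizable with roots of unity as eigenvalues, so it is bounded. Thus the orbit of $q$ is bounded, and so is the image of $A$.
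\end{proof}

\begin{proposition}\label{propdescent}
Let $N$ be a connected normal subgroup of $G$, and let $F\supset N$ be a subgroup all of whose elements are quasi-unipotent modulo $N$. Suppose that the image of $F$ in $\GL(\g/\n)$ is unbounded. Then there are a connected normal subgroup $N'\supsetneq N$ and a set $\Sigma\subset X$ with $\PD\Sigma\le d-1$ such that:
\begin{itemize}
\item[(i)] $N'x\subset\overline{Fx}$ for every $x\in X\setminus\Sigma$;
\item[(ii)] every $F$-invariant function in $L^2(X)$ is $N'$-invariant.
\end{itemize}
\end{proposition}

\begin{proof}
Write $Y_N=\bar G/\bar D$ with $\bar G=G/N$. By Lemma \ref{lemschur}, the closure of the image of $F$ in $\Aut\bar G$ contains an element $\alpha$ that generates an unbounded group. By continuity $\alpha$ is quasi-unipotent, so $\alpha_u\ne1$. Choose $h_j\in F$ whose images $\alpha_j$ converge to $\alpha$.

A compact subset of $Y_N$ of measure greater than $1/2$ meets each of its translates. So $h_jb_j\bar D=b_j'\bar D$ for some bounded sequences $b_j,b_j'$ in $\bar G$. We may assume that they converge, say to $b$ and $b'$. Then for every $x\in\bar G$,
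\[
h_jx\bar D=\alpha_j(xb_j^{-1})b_j'\bar D\longrightarrow\alpha(xb^{-1})b'\bar D .
\]
In the same way $h_j^{-1}x\bar D\to\alpha^{-1}(xb'^{-1})b\bar D$. Thus $h_j^{\pm1}\to\phi^{\pm1}$ pointwise, where $\phi$ is an affine map of $Y_N$ with linear part $\alpha$.

It follows that $\phi$ preserves every closed $F$-invariant subset of $Y_N$. Also $f\circ h_j\to f\circ\phi$ in $L^2$, first for $f\in C_c(Y_N)$ and then by density for all $f\in L^2(Y_N)$. So $\phi$ preserves every $F$-invariant function in $L^2(Y_N)$.

Apply Proposition \ref{propqu} to $\phi$. The group $M\subset\bar G$ is nontrivial, and we let $N'$ be its preimage in $G$. We obtain $\Sigma$ by lifting the exceptional hypersurfaces to $G$ and projecting them to $X$. By \S\ref{subfactors}, the set $\overline{Fx}$ and the $F$-invariant functions come from $Y_N$, so (i) and (ii) follow.
\end{proof}

\section{Dimension drop over an open set of fibers}\label{seclocal}

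A single translation need not be ergodic, so its closed invariant sets may have full dimension. We show that the dimension nevertheless drops on some open set that is invariant under a nontrivial normal subgroup.

\begin{proposition}\label{proplocal}
Suppose that $g\in G$ is not quasi-unipotent, and let $E\neq X$ be a closed set with $gE\subset E$. Then there is a nonempty open set $W$, with $gW=W$ and $N_gW=W$, such that $\PD(E\cap W)<d$.
\end{proposition}

\begin{notation}
For the rest of this section fix such $g$ and $E$, and put $U=X\setminus E$, $Y=Y_{N_g}$ and $\pi=\pi_{N_g}$. Since $g$ is quasi-unipotent modulo $N_g$, Proposition \ref{propqu}(i) applies to its action on $Y$.

In the notation of (A3), let $I$ be the set of $i$ for which $q_i(g)$ is not quasi-unipotent. For $i\in I$, the element $q_i(g)$ is exponentially mixing by (A4), and its horospherical subgroup is $q_i(H)$. Given $0<\delta\le1$, let $K_i\subset X_i$ be the set provided by Corollary \ref{corcusp} for the parameter $\delta'=\delta/(2\#I+2)$. For compact $C\subset Y$ put
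\[
K(C,\delta)=\pi^{-1}(C)\cap\bigcap_{i\in I}p_i^{-1}(K_i).
\]
If $i\notin I$, then $q_i(N_g)$ is trivial, so $p_i$ factors through $\pi$. By (A3), $K(C,\delta)$ is therefore compact.
\end{notation}

The first lemma takes the place of the effective equidistribution of unstable leaves, which is not available here. Its last step is a version of Mozes's observation \cite{Mozes} that invariance under an epimorphic subgroup forces further invariance.

\begin{lemma}\label{lemleaf}
If $\pi(x)\in\pi(U)$, then $Hx\cap U\ne\emptyset$.
\end{lemma}

\begin{proof}
The set $E_0=\{x':Hx'\subset E\}$ is closed and $H$-invariant, and $gE_0\subset E_0$. Suppose that $x\in E_0$, and let $C\subset\pi(U)$ be a compact neighborhood of $\pi(x)$. Put $K=K(C,1)$.

By (A1) there is an $H$-invariant probability measure $\omega$ on $\overline{Hx}$. The measure $g^k_*\omega$ is carried by $E_0\cap\pi^{-1}(g^k\pi(x))$. Corollary \ref{corcusp}(ii), applied to the measures $(p_i)_*\omega$, shows that $g^k_*\omega(K)\ge1/2$ for all large $k$ with $g^k\pi(x)\in C$. By Proposition \ref{propqu}(i) these $k$ have positive lower density. Hence any vague limit point $\omega_\infty$ of $\frac1n\sum_{k=1}^ng^k_*\omega$ is a finite $g$-invariant measure with $\omega_\infty(K\cap E_0)>0$.

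By (A1), for every $y\in X$ we have $\overline{Hy}=P_yy$ for a unique closed connected subgroup $P_y\supset H$, and this orbit has finite Riemannian volume. Let $\xi(y)$ be the vector in $\bigwedge^{\dim\p_y}\p_y\subset\bigwedge\g$, defined up to sign, whose norm is that volume. We have $\overline{Hgy}=g\overline{Hy}$, and $g$ acts on tangent vectors by $\Ad g$. Hence
\[
\xi(gy)=\pm\Ad(g)\xi(y).
\]
The function $\|\xi\|$ is Borel. Indeed, $\|\xi(h\Gamma)\|=\|\Ad(h)\xi_P\|$, where $P$ is the smallest member of the countable family $\mathcal P$ that contains $h^{-1}Hh$, and $\xi_P$ is the vector attached in the same way to $P\Gamma/\Gamma$.

By Poincar\'e recurrence for $\omega_\infty$, there is $y\in K\cap E_0$ such that $\|\Ad(g^n)\xi(y)\|$ tends to infinity neither as $n\to+\infty$ nor as $n\to-\infty$. Let $\alpha_h$ be the hyperbolic part of $\Ad g$, which multiplies each generalized eigenspace by the modulus of its eigenvalue. Then $\alpha_h$ fixes $\xi(y)$, so it preserves $\p_y$ and has determinant $1$ on it. As $\det\alpha_h=1$, it also has determinant $1$ on $\g/\p_y$. Its eigenvalues there are at most $1$, since $\g^+\subset\p_y$. So they all equal $1$, which means that $\g^-\subset\p_y$.

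Thus $N_g\subset P_y$, and the whole fiber $\overline{N_gy}$ lies in $P_yy\subset E$. This contradicts $\pi(y)\in C\subset\pi(U)$.
\end{proof}

The second lemma says that each visit to a compact set from which the hole can be reached along $H$ costs a surviving orbit a definite factor.

\begin{lemma}\label{lemhole}
Let $K\subset X$ be compact and $O\subset X$ open, with $K\subset HO$. There is $c>0$ such that for all sufficiently large $m$ and all $n,t\ge0$,
\[
\mu\big\{z: g^{mk}z\notin O\text{ for }1\le k\le n,\ \ \#\{1\le k\le n:g^{mk}z\in K\}\ge t\big\}\le(1+c)^{-t}.
\]
\end{lemma}

\begin{proof}
By compactness there are $r>0$ and $w_1,\dots,w_J\in\g^+$ such that whenever $\dist(x,K)\le r$, one of the points $\exp(w_j)x$ lies in $\sigma_rO$. Put $w_0=0$ and $c=1/(J+1)$. Let $j_1,\dots,j_n$ be independent and uniform in $\{0,\dots,J\}$, and apply Lemma \ref{lemshadow} with $a=g^m$ and $v_k=w_{j_k}$. If $m$ is large, then $\dist(a^kz,x_k)\le r$ for all $k\le n$, whatever the value of $n$. Define
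\[
\vartheta_k=\begin{cases}0&\text{if }x_k\in\sigma_rO,\\
2&\text{if $x_k\notin\sigma_rO$, $j_k=0$ and $\dist(x_k,K)\le r$},\\
1&\text{otherwise.}\end{cases}
\]
Condition on $x_0,j_1,\dots,j_{k-1}$. At most one of the $J+1$ values of $j_k$ gives $\vartheta_k=2$. If one does, then $\dist(ax_{k-1},K)\le r$, so another gives $\vartheta_k=0$. The conditional mean of $\vartheta_k$ is therefore at most $1$, and $\EE\prod_k\vartheta_k\le1$.

Now suppose that $z$ lies in the set to be estimated. Then no $\vartheta_k$ vanishes, and $\vartheta_k=2$ whenever $a^kz\in K$ and $j_k=0$. Since $z$ is independent of $(j_1,\dots,j_n)$, we get $\EE(\prod_k\vartheta_k\mid z)\ge(1+c)^t$. As $z$ has law $\mu$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proplocal}]
Choose a nonzero continuous function $\varphi:Y\to[0,1]$ with compact support $C\subset\pi(U)$. By Proposition \ref{propqu}(i), the closed sets
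\[
\Big\{y\in Y:\sum_{k=1}^n\varphi(g^ky)\ge\frac nj\text{ for all }n\ge j\Big\},\qquad j=1,2,\dots,
\]
cover the open set $\{\varphi>0\}$. By Baire's theorem, one of them, say with index $j_0$, has nonempty interior $A$. Put
\[
\delta=\frac1{2j_0},\qquad W_l=g^l\pi^{-1}(A),\qquad W=\bigcup_{l\in\Z}W_l .
\]
For each $l$ and all sufficiently large $n$, depending on $l$, we have
\begin{equation}\label{visits}
\#\{1\le k\le n:g^kx\in\pi^{-1}(C)\}\ge2\delta n-|l|\ge\delta n\qquad(x\in W_l).
\end{equation}

Let $K=K(C,\delta)$. By Lemma \ref{lemleaf} we have $K\subset HU$, and by compactness $K\subset H\sigma_rU$ for some $r>0$. Fix $m$ large enough for Lemma \ref{lemhole}, with $O=\sigma_rU$, and for Corollary \ref{corcusp}(i) on each $X_i$ with $i\in I$.

Let $n$ be large, and suppose that $x\in W_l$ satisfies $g^kx\notin\sigma_rU$ for $1\le k\le mn$. By \eqref{visits}, there is $0\le j<m$ such that $z=g^{-j}x$ has $g^{mk}z\in\pi^{-1}(C)$ for at least $\delta n$ values of $k\in\{1,\dots,n\}$. Then either there is $i\in I$ with $p_i(g^{mk}z)\notin K_i$ for at least $\delta'n$ of these values, or $g^{mk}z\in K$ for at least $\delta n/2$ of them. Corollary \ref{corcusp}(i) and Lemma \ref{lemhole} give
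\[
\mu\{x\in W_l:g^kx\notin\sigma_rU\text{ for }1\le k\le mn\}\le m\big(\#I\cdot2^{-n}+(1+c)^{-\delta n/2}\big).
\]
The rate of decay does not depend on $l$. Since $E\subset E(g,U)$, Lemma \ref{lemcover} shows that $\sup_l\PD(E\cap W_l)<d$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}

\begin{proof}[Proof of (i)]
Let $F$ be ergodic. We prove the following statement for every connected normal subgroup $N$, by downward induction on $\dim N$:
\begin{equation}\label{claim}
\text{every closed set $E\ne X$ with $FE\subset E$ and $NE=E$ has $\PD E<d$.}
\end{equation}
For $N=G$ the set $E$ is empty, and the case $N=\{e\}$ is what we want. Fix $N$ and $E$, assume \eqref{claim} for all larger subgroups, and put
\[
F_1=\{h\in G:hE\subset E\}.
\]
This is a semigroup containing $F$ and $N$.

\emph{Case 1: some $g\in F_1$ is not quasi-unipotent modulo $N$.} Then $N'=NN_g$ is larger than $N$. Let $W$ be given by Proposition \ref{proplocal}, and let $E'=E(F_1,W)$. This is a proper closed set with $F_1E'\subset E'$. It is invariant under $N$ because $N\subset F_1$, and under $N_g$ because $N_g$ is normal and preserves $W$. By induction $\PD E'<d$.

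The complement of $E'$ is the union of the open sets $h^{-1}W$ with $h\in F_1$, and hence of countably many of them. Since
\[
E\cap h^{-1}W\subset h^{-1}(E\cap W),
\]
we get $\PD(E\setminus E')\le\PD(E\cap W)<d$. Thus $\PD E<d$.

\emph{Case 2: every element of $F_1$ is quasi-unipotent modulo $N$.} Let $h\in F_1$ and $y\in\pi_N(E)$. By Proposition \ref{propqu}(i), $y$ is a limit of points $h^ky$ with $k\ge1$, and these lie in the closed set $h\pi_N(E)$. Hence $hE=E$, and $F_1$ is a group.

Suppose first that its image in $\GL(\g/\n)$ is bounded. Then it preserves a Euclidean norm on $\g/\n$. The corresponding right-invariant metric on $G/N$ induces a metric on $Y_N$ for which $F_1$ acts by isometries. If $E$ were nonempty, then $x\mapsto\min(1,\dist(\pi_N(x),\pi_N(E)))$ would be a nonconstant continuous invariant function, contrary to ergodicity. So $E$ is empty.

Suppose now that the image is unbounded, and let $N'$ and $\Sigma$ be given by Proposition \ref{propdescent}. The set $E'=\{x:N'x\subset E\}$ is closed, proper, and invariant under $F_1$ and $N'$. So $\PD E'<d$ by induction. Since $E\subset E'\cup\Sigma$, this proves \eqref{claim}.
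\end{proof}

\begin{proof}[Proof of (ii)]
Let $f\in L^2(X)$ be real, nonconstant and $F$-invariant. Its stabilizer $F_1$ is a closed subgroup of $G$ containing $F$. Let $N$ be the largest connected normal subgroup of $G$ contained in $F_1$. By (A2), $N_g\subset N$ for every $g\in F_1$. By Proposition \ref{propdescent}(ii) and the maximality of $N$, the image of $F_1$ in $\GL(\g/\n)$ is bounded, so it preserves a Euclidean norm.

Regard $f$ as a function on $Y_N$. Let $\chi$ be a smooth radial probability density on $\g/\n$ supported near $0$, and put
\[
\varphi(y)=\int_{\g/\n}f(\exp(v)y)\chi(v)\,dv .
\]
This function is smooth and $F_1$-invariant. It tends to $f$ in $L^2$ as the support of $\chi$ shrinks, so $\varphi\circ\pi_N$ is nonconstant for a suitable $\chi$.
\end{proof}

\section{Small holes}\label{secsmall}

We now prove Theorem \ref{thmeff}. Let $g$ be exponentially mixing, and put $\Lambda=\max(2,\|\Ad g\|,\|\Ad g^{-1}\|)$.

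\subsection{General holes}
Let $s$ be small, and let $m$ be the least integer such that $r=e^{-\kappa m}\le s/2$. Then $m_0\le m\lesssim\log(1/s)$. We may assume that $\gamma=\mu(\sigma_sU)-s$ is positive. If $\psi$ is the indicator function of $X\setminus\sigma_rU$, then $\psi^{[r]}$ vanishes on $\sigma_sU$. Proposition \ref{propproduct} gives
\[
\mu\{x:g^{mk}x\notin\sigma_rU\text{ for }1\le k\le n\}\le(1-\gamma)^n\le e^{-\gamma n}.
\]
By Lemma \ref{lemcover} with $a=g^m$, we get $\PD E(g,U)\le d-\gamma/(m\log\Lambda)$. This proves Theorem \ref{thmeff}(i).

\subsection{Balls}
The logarithm in (i) appears because the orbit is inspected only once in every $m$ steps. We compensate by replacing the ball with the union of about $\log(1/r)$ of its preimages. For this we must bound their overlaps, uniformly in the center of the ball.

\begin{lemma}\label{lemreturn}
There are $r_0,c_1>0$ such that for all $x_0\in X$, $0<r\le r_0$ and $j\ge0$ with $\Lambda^j\le r^{-1/2}$, the balls $B=B(x_0,r)$ and $B'=B(x_0,r/2)$ satisfy
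\[
\mu(B'\cap g^{-j}B')\lesssim e^{-c_1j}\mu(B),
\]
with an implied constant independent of $x_0$, $r$ and $j$.
\end{lemma}

\begin{proof}
First, neither $g$ nor any $q_i(g)$ is quasi-unipotent. Otherwise take a nonzero smooth compactly supported function of mean zero on $X$ or $X_i$, and view it as a function $f_1$ on $X$. The Sobolev norms of $f_2=f_1\circ g^m$ grow polynomially in $m$, which contradicts Definition \ref{defmix}.

We claim that there are $\epsilon_0,c_0>0$ with the following property. For every $x_0$ there are a subspace $\mathfrak z\subset\g$ and a unit vector $v\in\g^+\cup\g^-$ such that $\dist(v,\mathfrak z)\ge c_0$, and $\log h\in\mathfrak z$ for every $h\in B_{\epsilon_0}$ that fixes $x_0$. If $X$ is compact, take $\epsilon_0$ small and $\mathfrak z=0$. If not, there is at least one factor $G_i$. The image of $\n_g$ in $\g_i$ is a nonzero ideal, so $\n_g$ is not nilpotent. Thus no nilpotent subalgebra contains $\g^+\cup\g^-$. The nilpotent subalgebras of each dimension form a compact subset of the Grassmannian, so the claim follows from (A5).

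Since $\mu(B'\cap g^{-j}B')=\mu(B'\cap g^jB')$, we may replace $g$ by $g^{-1}$ and assume that $v\in\g^+$. Put $v_j=\Ad(g^{-j})v$ and $t_j=r/(2\|v_j\|)$, so that $t_j\le r\Lambda^j\le r^{1/2}$. For $x\in X$ let
\[
A_x=\{t\in[-t_j,t_j]:\exp(tv_j)x\in B'\cap g^{-j}B'\}.
\]
This set is empty unless $x\in B$. If $t,t'\in A_x$, then $\exp(tv)g^jx=bx_0$ and $\exp(t'v)g^jx=b'x_0$ for some $b,b'\in B_r$. So $h=b^{-1}\exp((t-t')v)b'$ fixes $x_0$. For small $r_0$ we have $h\in B_{\epsilon_0}$ and $\log h=(t-t')v+O(r)$, whence $|t-t'|\lesssim r$. Integrating the length of $A_x$ over $x$ gives
\[
2t_j\,\mu(B'\cap g^{-j}B')\lesssim r\,\mu(B).
\]
Since $\|v_j\|$ decays exponentially, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmeff}(ii)]
Shrinking a ball enlarges $E(g,B)$, and $\mu(B)\le1$. So it suffices to treat embedded balls $B=B(x_0,r)$ whose radius is below a fixed small constant. For these, $\mu(B)$ and $\mu(B')$ are comparable to $r^d$. Put
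\[
J=\Big\lfloor\frac{\log(1/r)}{2\log\Lambda}\Big\rfloor,\qquad U=\bigcup_{j=0}^{J-1}g^{-j}B,\qquad U'=\bigcup_{j=0}^{J-1}g^{-j}B',\qquad s=r^{d+1}.
\]
Then $E(g,B)\subset E(g,U)$. Also $U'\subset\sigma_sU$, because $\Lambda^Js<r/2$. By the Cauchy--Schwarz inequality and Lemma \ref{lemreturn},
\[
\mu(U')\ge\frac{(J\mu(B'))^2}{\sum_{i,j<J}\mu(g^{-i}B'\cap g^{-j}B')}\gtrsim Jr^d .
\]
Since $\log(1/s)\lesssim J$, part (i) gives $d-\PD E(g,B)\gtrsim r^d$.
\end{proof}

\section{Directions for further research}\label{secopen}

We close with three questions that our arguments do not answer.
\begin{itemize}
\item The drop in Theorem \ref{thmDDC} is not effective, because the proof uses Ratner's theorems and Baire's theorem. Can it be estimated in terms of the hole, for instance for the product of the geodesic and horocycle flows?
\item We have assumed that $G$ is connected, as in \cite{KMi3}. Does Theorem \ref{main} extend to semigroups of affine maps? The obstacle is that such a semigroup need not normalize $N_g$.
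\item Proposition \ref{propabstract} gives an inequality where \cite{DFSU} has an equation. For an exponentially mixing $g$, is there a Banach space on which the translation itself has a spectral gap, and on which multiplication by smooth functions is bounded?
\end{itemize}

\appendix
\section{Orbits that eventually avoid the hole}\label{appendix}

For unbounded $F$, the conjecture is also posed in \cite{KMi2} for the larger set
\[
\widetilde E(F,U)=\big\{x\in X:\{h\in F:hx\in U\}\text{ is relatively compact in }G\big\}.
\]
Here $G$ need not be simply connected. Propositions \ref{propqu}(i) and \ref{proplocal} still apply to translations of $X$, after lifting them to the universal cover.

\begin{corollary}
If $F$ is an unbounded ergodic subsemigroup of $G$ and $U$ is nonempty and open, then $\PD\widetilde E(F,U)<d$.
\end{corollary}

\begin{proof}
The set $\widetilde E=\widetilde E(F,U)$ satisfies $F\widetilde E\subset\widetilde E$. It suffices to find a nonempty open set $W$ with $\PD(\widetilde E\cap W)<d$. Indeed, $\widetilde E$ is then covered by $E(F,W)$ and countably many translates of $\widetilde E\cap W$, and Theorem \ref{thmDDC} applies.

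Suppose that some $g\in F$ is not quasi-unipotent. Then $g^k\to\infty$, so $\widetilde E\subset\bigcup_kg^{-k}E(g,U)$. Let $W$ be given by Proposition \ref{proplocal} for $E(g,U)$. Since $gW=W$, it has the required property.

Suppose now that all elements of $F$, and hence of $\overline F$, are quasi-unipotent. We claim that $\widetilde E\cap U=\emptyset$, so that we may take $W=U$. If $x\in\widetilde E\cap U$, then since $U$ is open, the set $\{h\in\overline F:hx\in U\}$ lies in a compact set $Q$. By Proposition \ref{propqu}(i), every $h\in\overline F$ has $h^k\in Q$ for infinitely many $k\ge1$. So the closure of its positive powers is a compact group. Hence $\overline F$ is a closed subgroup, and $\Ad\overline F$ is bounded by Lemma \ref{lemschur}.

We may therefore choose the metric so that $\overline F$ acts by isometries. Take $\epsilon>0$ with $B(x,2\epsilon)\subset U$. Since $F$ is unbounded, there are $h_1,h_2,\ldots\in F$ with $h_i^{-1}h_j\notin Q$ for all $i<j$. The balls $h_iB(x,\epsilon)$ are then disjoint and have the same positive measure, which is impossible.
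\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, \emph{Deterministic simulation in LOGSPACE}, Proc. 19th ACM Symposium on Theory of Computing (1987), 132--140.

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on finite volume homogeneous spaces}, Invent. Math. \textbf{187} (2012), 37--59.

\bibitem{BM} J. Brezin and C. C. Moore, \emph{Flows on homogeneous spaces: a new look}, Amer. J. Math. \textbf{103} (1981), 571--613.

\bibitem{CR} C. W. Curtis and I. Reiner, \emph{Representation theory of finite groups and associative algebras}, Interscience, 1962.

\bibitem{Dani} S. G. Dani, \emph{Divergent trajectories of flows on homogeneous spaces and Diophantine approximation}, J. Reine Angew. Math. \textbf{359} (1985), 55--89.

\bibitem{DM} S. G. Dani and G. A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. \textbf{16} (1993), 91--137.

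\bibitem{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, \emph{Hausdorff dimensions of perturbations of a conformal iterated function system via thermodynamic formalism}, Selecta Math. (N.S.) \textbf{29} (2023).

\bibitem{EKP} M. Einsiedler, S. Kadyrov and A. Pohl, \emph{Escape of mass and entropy for diagonal flows in real rank one situations}, Israel J. Math. \textbf{210} (2015), 245--295.

\bibitem{EMM} A. Eskin, G. A. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. (2) \textbf{147} (1998), 93--141.

\bibitem{FP} A. Ferguson and M. Pollicott, \emph{Escape rates for Gibbs measures}, Ergodic Theory Dynam. Systems \textbf{32} (2012), 961--988.

\bibitem{GS} L. Guan and R. Shi, \emph{Hausdorff dimension of divergent trajectories on homogeneous spaces}, Compos. Math. \textbf{156} (2020), 340--359.

\bibitem{Hensley} D. Hensley, \emph{Continued fraction Cantor sets, Hausdorff dimension, and functional analysis}, J. Number Theory \textbf{40} (1992), 336--358.

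\bibitem{Jarnik} V. Jarn\'ik, \emph{Zur metrischen Theorie der diophantischen Approximationen}, Prace Mat.-Fiz. \textbf{36} (1928--29), 91--106.

\bibitem{Kadyrov} S. Kadyrov, \emph{Exceptional sets in homogeneous spaces and Hausdorff dimension}, Dyn. Syst. \textbf{30} (2015), 149--157; arXiv:1411.0803.

\bibitem{Khayutin} I. Khayutin, \emph{Large deviations and effective equidistribution}, Int. Math. Res. Not. IMRN (2017), 3050--3106.

\bibitem{KimMor} T. Kim and R. Mor, \emph{Large deviations and applications in homogeneous dynamics}, arXiv:2610.32814 (2026).

\bibitem{KM96} D. Kleinbock and G. A. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2 \textbf{171} (1996), 141--172.

\bibitem{KM99} D. Kleinbock and G. A. Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. \textbf{138} (1999), 451--494.

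\bibitem{KMi1} D. Kleinbock and S. Mirzadeh, \emph{Dimension estimates for the set of points with non-dense orbit in homogeneous spaces}, Math. Z. \textbf{295} (2020), 1355--1383.

\bibitem{KMi2} D. Kleinbock and S. Mirzadeh, \emph{On the dimension drop conjecture for diagonal flows on the space of lattices}, Adv. Math. \textbf{425} (2023); arXiv:2010.14065.

\bibitem{KMi3} D. Kleinbock and S. Mirzadeh, \emph{Dimension drop for diagonalizable flows on homogeneous spaces}, J. Mod. Dyn. \textbf{20} (2024), 441--478; arXiv:2207.13155.

\bibitem{Moore} C. C. Moore, \emph{The Mautner phenomenon for general unitary representations}, Pacific J. Math. \textbf{86} (1980), 155--169.

\bibitem{Mozes} S. Mozes, \emph{Epimorphic subgroups and invariant measures}, Ergodic Theory Dynam. Systems \textbf{15} (1995), 1207--1210.

\bibitem{Rag} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

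\bibitem{Ratner} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. \textbf{63} (1991), 235--280.

\bibitem{Starkov} A. N. Starkov, \emph{Dynamical systems on homogeneous spaces}, Transl. Math. Monogr. \textbf{190}, Amer. Math. Soc., 2000.

\bibitem{Witte} D. Witte, \emph{Measurable quotients of unipotent translations on homogeneous spaces}, Trans. Amer. Math. Soc. \textbf{345} (1994), 577--594.

\end{thebibliography}

\end{document}
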